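\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=*}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}\newcommand{\OO}{\mathcal O}\newcommand{\m}{\mathfrak m}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}\newcommand{\cM}{\mathcal M}\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}
\newcommand{\bH}{\mathbf H}\newcommand{\bV}{\mathbf V}
\newcommand{\bA}{\mathbf A}\newcommand{\bK}{\mathbf K}
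\newcommand{\rb}{\bar\rho}\newcommand{\eps}{\varepsilon}\newcommand{\Eb}{\overline E}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\type}{type}\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Modularity theorems for Eisenstein cohomology in all levels prime to $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge5$ be prime and $2\le k\le p-2$. At every Eisenstein maximal ideal, we identify the integral compactly supported cohomology in weight $k$ of the tower of modular curves of level prime to $p$, with its Galois and $\GL_2$ actions, with coherent cohomology on the derived space of Fontaine--Laffaille Galois representations. This is the formula conjectured by Emerton and Zhu, and it includes the fundamental class in weight $2$. The isomorphisms $R\cong\TT$ of Lang--M\"uller--Palvannan at level $N^2$ are recovered from one eigenspace of complex conjugation on the Whittaker coinvariants.
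\end{abstract}

\maketitle

\section{Introduction}

Let $p\ge5$ be a prime and $\omega$ the mod-$p$ cyclotomic character. The weight-$2$ Hecke algebra attached to $\omega\oplus1$ is known to be a deformation ring at prime level $\Gamma_0(N)$ \cite{CE,WWE20}, at certain squarefree levels \cite{WWE21}, and at level $\Gamma_0(N^2)$ for primes $N\equiv-1\bmod p$ \cite{LW}. For primes $N\equiv1\bmod p$, Lang, M\"uller and Palvannan \cite{LMP} prove such theorems at the levels $\Gamma_1(N)$, $\Gamma_0(N^2)$ and $\Gamma_1(N^2)$. They start from level $\Gamma_0(N)$ and use the freeness theorem of \cite{LPW}. Each of these results describes a ring at one level. We prove a modularity theorem for the cohomology on which these rings act, at all levels prime to $p$ at once.

Fix a weight $2\le k\le p-2$, a finite nonempty set $S$ of primes different from $p$, and an odd representation
\[
\rb=\omega^{k-1}\bar\chi_1\oplus\bar\chi_2
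\]
over $\overline\F_p$, with $\bar\chi_1,\bar\chi_2$ unramified outside $S$. Every Eisenstein maximal ideal $\m$ of weight $k$ and level prime to $p$ comes from such data. We call $\rb$ \emph{exceptional} if $k=2$ and $\bar\chi_1=\bar\chi_2$, as in the works above. Put $\OO=W(\overline\F_p)$, $G=\prod_{\ell\in S}\GL_2(\Q_\ell)$ and $G'=\prod_{\ell\in S}\SL_2(\Q_\ell)$. For a compact open $K\subset G$, let $Y_K$ be the modular curve over $\overline\Q$ of level $K$ at $S$ and level one elsewhere, and let $\cF$ be its weight-$k$ local system. On the Hecke side we consider
\[
\bH^i=\varinjlim_K\bigl(H^i_c(Y_K,\cF(k-1))\otimes\OO\bigr)_\m .
\]
It has commuting actions of $G$ and of the Galois group $\cG$ of the maximal extension of $\Q$ unramified outside $S\cup\{p,\infty\}$.

On the Galois side, let $A$ be the universal ring for lifts of $\rb$ to $\cG$ that are Fontaine--Laffaille at $p$ and diagonal on a fixed complex conjugation. Let $\cV$ be the universal lift. Conjugation by diagonal matrices grades $A$ and $\cV$, and the degree-$0$ part $R=A_0$ is the pseudodeformation ring. Let $\Lambda$ be the completed tensor product of the local lifting rings at the primes in $S$. It carries the representation $\cL$ of $G$ given by the local Langlands correspondence in families. Restriction to decomposition groups defines a morphism $f$ from the spectrum of the derived version of $A$ to that of $\Lambda$. The complex $f^!\cL$ is written out in Definition~\ref{def:shriek}. Our main theorem is the following.

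\begin{theoremA}\label{thmA}
For every integer $i$ there is an isomorphism of $R[\cG\times G]$-modules
\[
\bH^{i+1}\cong\bigl(\cV\otimes_AH^i(f^!\cL)\bigr)_0 .
\]
\end{theoremA}

There is no hypothesis on the primes in $S$ or on any Selmer group. Taking the part of degree $0$ amounts to taking global sections on the stack of Galois representations. Thus Theorem~\ref{thmA} is the localization at $\m$ of the formula conjectured by Emerton and Zhu (see \cite{Zhu} and \cite[Conjecture 9.3.2]{EGH}), with the local sheaves taken to be $\cL$ at $S$ and a line bundle on the Fontaine--Laffaille locus at $p$. We compare cohomology groups rather than complexes, and we do not treat levels divisible by $p$ or weights $k\ge p-1$. For irreducible $\rb$, results of this kind are due to Emerton \cite{Em} and to Johansson--Newton--Wang-Erickson \cite{JNW}.

In the middle degree the theorem can be stated without derived rings. Put $\Pi=(\cV\otimes_\Lambda\cL)_0$.

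\begin{theoremA}\label{thmB}
We have $\bH^1\cong\Pi/\Pi^{G'}$, and $\Pi^{G'}=0$ unless $\rb$ is exceptional. Consequently, for every compact open $K\subset G$,
\[
\bigl(H^1_c(Y_K,\cF(k-1))\otimes\OO\bigr)_\m\cong(\Pi/\Pi^{G'})^K,
\]
compatibly with $\cG$ and with all Hecke operators away from $p$.
\end{theoremA}

Statements about rings follow by taking coinvariants. For $J\subseteq S$, take Jacquet modules of $\bH^1$ at the primes in $J$ and Whittaker coinvariants at the other primes. Let $\TT_J$ be the algebra of endomorphisms of the result generated by the Hecke operators away from $S\cup\{p\}$ and by the diagonal tori at $J$. Its Galois counterpart $R_J$ is defined like $R$, after adjoining at each $\ell\in J$ the characters attached to a stable line (see \S\ref{sec:global}). In particular $R_\emptyset=R$. Let $\Delta$ be the maximal $p$-quotient of $\prod_{\ell\in S}\F_\ell^\times$.

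\begin{theoremA}\label{thmC}
The natural surjection $R_J\to\TT_J$ is an isomorphism, unless $\rb$ is exceptional and $J=S$. In that case its kernel is free of rank one over $\OO[\Delta]$.
\end{theoremA}

For $\rb=\omega\oplus1$, $S=\{N\}$ and $J=\emptyset$, this gives the two isomorphisms of level $N^2$ in \cite{LMP}; see Remark~\ref{rem:LMP}. The case $J=S$ is, up to twisting, the counterpart of level $\Gamma_1(\prod\ell)$ with the operators $U_\ell$ included. The kernel there accounts for the twists of $E_2$, and it is this kernel that reappears as $\bH^2$ in Theorem~\ref{thmA}. Hsu, Pozzi and Wang-Erickson \cite{HPW} conjecture a kernel of this kind for their own deformation rings, and suggest that it is linked to the fundamental class in the Emerton--Zhu formula.

The work of Skinner--Wiles \cite{SW}, Pan \cite{Pan} and Newton--Thorne \cite{NT} shows that $R$ is finite over $\OO$ and determines $R[1/p]$, so the problem is an integral one. For irreducible $\rb$, B\"ockle \cite{Bo} observed that finiteness and a count of relations force flatness. Here $A$ need not be a complete intersection of the expected dimension. We count generators and relations separately in each degree, and find that the resulting Koszul complex is acyclic in degrees $0$ and $-1$. These are the two degrees that occur in Theorem~\ref{thmA}. In the exceptional case the relations satisfy one syzygy, which gives rise to a periodic complex and to $\bH^2$.

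\subsection{Leitfaden}
Section~\ref{sec:hecke} collects what we need about $\bH^1$. Section~\ref{sec:def} introduces the deformation rings and computes $\Pi[1/p]$. Section~\ref{sec:boot} contains the commutative algebra and the proof of Theorem~\ref{thmB}. Section~\ref{sec:fund} treats the exceptional case and completes the proofs of Theorems~\ref{thmA} and~\ref{thmC}.

\subsection{Notation}
Put $\F=\overline\F_p$, $E=\OO[1/p]$ and $M=\prod_{\ell\in S}\ell$. Our deformation rings arise by completed base change from rings with finite residue field, and results quoted for finite residue fields are applied before this base change.

Let $\cG_v$ be the absolute Galois group of $\Q_v$, let $\iota\in\cG$ be a complex conjugation, and let $\eps$ be the cyclotomic character. Local class field theory is normalized so that $\eps$ corresponds to $|\cdot|_\ell$. Write $\bar\mu_1=\omega^{k-1}\bar\chi_1$ and $\bar\mu_2=\bar\chi_2$. Let $e_i\in\{(1\pm\iota)/2\}$ be the idempotent that is the identity on $\bar\mu_i$. We write $U=\prod U_\ell$ for the upper unipotent subgroup of $G$, and $D_\ell$ for the diagonal torus of $\GL_2(\Q_\ell)$.

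The word \emph{degree} always refers to the grading by diagonal matrices. The homological degree of a term in a complex is called its \emph{position}, and $H^i=H_{-i}$.

\section{Hecke modules}\label{sec:hecke}

In this section we recall the structure of $\bH^1[1/p]$ and prove two integral properties of $\bH^1$.

\subsection{Smooth representations}
Fix characters $\psi_\ell\colon\Q_\ell\to\OO^\times$ with kernel $\Z_\ell$. For $J\subseteq S$ and a smooth $\OO[G]$-module $V$, let $r_JV$ be the coinvariants for the character of $U$ that is trivial on $U_\ell$ for $\ell\in J$ and equals $\psi_\ell$ for $\ell\notin J$. Let $V^\flat$ consist of the vectors that, for every $\ell\in S$, are fixed by $\sm{\Z_\ell^\times}{\Z_\ell}01$ and killed by $\sum_{x\bmod\ell}\sm\ell x01$.

\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item The functors $r_J$ are exact, and $V^\flat\to r_\emptyset V$ is an isomorphism.
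\item If $r_JV=0$ for all $J\ne S$, then $G'$ acts trivially on $V$, and $V=r_SV$.
\item If $V$ is admissible over $\F$ with smooth dual $V^\vee$, and $\dim V^\flat<\infty$, then $\dim(V^\vee)^\flat=\dim V^\flat$.
\end{enumerate}
\end{lemma}

\begin{proof}
As in \cite{BZ}, the Fourier transform on $U$ identifies $V$ with the compactly supported sections of a sheaf on $\prod\Q_\ell$, whose stalks are the twisted coinvariants. The torus permutes the stalks, and its orbits are indexed by the sets $J$. The elements of $V^\flat$ are the sections that are supported on $\prod\Z_\ell^\times$ and invariant under this group. This gives (i). In (ii) the sheaf is supported at $0$. So $U$ acts trivially, and hence so does its normal closure $G'$.

For (iii), let $e$ be the product over $\ell$ of the differences of the averaging idempotents of $\sm{1+\ell\Z_\ell}{\Z_\ell}01$ and $\sm{1+\ell\Z_\ell}{\ell^{-1}\Z_\ell}01$. The sheaf description gives $\dim eV=\varphi(M)\dim V^\flat$, and $eV^\vee$ injects into the dual of $eV$. This gives one inequality, and the other follows by symmetry.
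\end{proof}

For characters $\mu,\mu'$ of $\cG_\ell$, let $\xi(\mu,\mu')$ be the character $\diag(a,d)\mapsto\mu(a)(\mu'\eps^{-1})(d)$ of $D_\ell$. Let $I(\mu,\mu')$ be its unnormalized induction from the upper Borel subgroup. To a two-dimensional representation $\rho$ of $\cG_\ell$ in characteristic $0$ we attach $\pi(\rho)$, with central character $\eps^{-1}\det\rho$, as follows.
\begin{itemize}[leftmargin=*]
\item If $\rho$ is irreducible, $\pi(\rho)$ is the corresponding supercuspidal representation.
\item If $\rho$ is a nonsplit extension of $\mu$ by $\eps\mu$, it is the Steinberg quotient $I(\mu,\eps\mu)/(\mu\circ\det)$.
\item Otherwise $\pi(\rho)=I(\mu,\mu')$, where $\rho^{\rm ss}=\mu\oplus\mu'$ is ordered so that $\mu\ne\eps\mu'$.
\end{itemize}
Up to normalization, this is the dual of the modified correspondence of \cite{EH}. If $\rho^{\rm ss}$ is not a sum of two equal characters, the usual computation of Jacquet modules gives
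\begin{equation}\label{eq:jac}
\pi(\rho)_{U_\ell}=\bigoplus_{L\text{ a stable line}}\xi(L,\rho/L).
\end{equation}

\subsection{Cohomology of modular curves}
Here $\cF$ is the $(k-2)$-nd symmetric power of the relative $H^1$ of the universal elliptic curve. Put $\bH=\bH^1$. Since $H^0_c$ vanishes for any local system, $\bH$ is torsion-free, and the Hochschild--Serre spectral sequence shows that $\bH^K$ is the localized cohomology of $Y_K$ for every $K$.

Let $\Sigma$ index the following representations $\rho_x$ of $\cG$ over $\Eb$:
\begin{itemize}[leftmargin=*]
\item those attached to cuspidal newforms of weight $k$ and level prime to $p$, with residual semisimplification $\rb$;
\item the sums $\eps^{k-1}\chi_1\oplus\chi_2$, where $\chi_i$ is a finite-order lift of $\bar\chi_i$ unramified at $p$.
\end{itemize}
Put $\pi_x=\bigotimes_{\ell\in S}\pi(\rho_x|_{\cG_\ell})$. We normalize the canonical models and the action of $G$ so that the theorems of Deligne, Langlands and Carayol \cite{Car}, together with the description of the cusps, read
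\begin{equation}\label{eq:Hx}
\bH\otimes\Eb=\bigoplus_{x\in\Sigma}\bH_x,\qquad
\bH_x=\begin{cases}\rho_x\otimes\pi_x&\text{if $\rho_x$ is irreducible,}\\
\eps^{k-1}\chi_1\otimes(\pi_x/\pi_x^{G'})&\text{otherwise.}\end{cases}
\end{equation}
Here $\pi_x^{G'}=0$ unless $\rho_x=\eps\chi\oplus\chi$, in which case it is the line $\chi\circ\det$. No constituent of $\bH_x$ is trivial on $G'$, so $\bH^{G'}=0$. The algebra $\TT_\emptyset\subset\prod_\Sigma\Eb$ is generated by the traces of the $\rho_x$.

The group $H^2_c$ is a module of coinvariants. It vanishes for $k>2$, and for $k=2$ it is free on the set of components. So $\bH^2=0$ unless $\rb$ is exceptional. For $\rb=\omega\oplus1$, let $\nu\colon\cG\to\OO[\Delta]^\times$ be the tautological character. Then
\begin{equation}\label{eq:H2}
\bH^2\cong\OO[\Delta],
\end{equation}
where $\cG$ acts by $\nu$, the group $G$ acts by $\nu\circ\det$, and the Hecke eigenvalues are those of $\eps\nu\oplus\nu$.

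As $\bH^2$ is torsion-free, $\bH/p$ is the localized cohomology with coefficients modulo $p$. By Poincar\'e duality, its smooth dual $\bV$ is a summand of $\varinjlim H^1(Y_K,\cF\otimes\F)$, up to a twist of the action of $G$.

The next lemma is the multiplicity one argument of Mazur and of Faltings--Jordan.

\begin{lemma}\label{lem:mult}
The spaces $e_1\bH^\flat/\m e_1\bH^\flat$ and $(e_2\bH^\flat/p)[\m]$ have dimension at most one.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:smooth} it suffices to bound $e_1\bV[\m]^\flat$ and $e_2(\bH/p)[\m]^\flat$. The closure of $\Gamma_1(M^n)$ in $G'$ has pro-order prime to $p$. Hence $\bV[\m]^\flat$ is the union over $n$ of the subspaces of $H^1(Y_1(M^n),\cF\otimes\F)$ killed by $\m$ and by the classical operators $U_\ell$ for $\ell\in S$. The same holds for $(\bH/p)[\m]^\flat(1-k)$, with $H^1_c$ in place of $H^1$.

By \cite{FJ}, since $k<p$, these cohomology groups are Fontaine--Laffaille at $p$. Moreover $\mathrm{Fil}^{k-1}$ of the associated module is Hecke-equivariantly the space of mod-$p$ modular forms of weight $k$ in the case of $H^1$, and of cusp forms in the case of $H^1_c$. The functor $\mathrm{Fil}^{k-1}$ is exact, and its dimension counts the constituents on which inertia acts by $\omega^{1-k}$. These are the constituents detected by $e_1$ in the first case and by $e_2$ in the second.

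It remains to show that a mod-$p$ eigenform $g$ for the operators away from $p$ vanishes if $a_1(g)=0$. Such a form has $a_n(g)=0$ for all $n$ prime to $p$, so it is killed by $q\,d/dq$. This operator is injective in weights $1\le k\le p-2$ \cite{Ka}.
\end{proof}

We also need Ihara's lemma, in a form that holds at Eisenstein ideals. The proof is the usual one via the congruence subgroup property, as in \cite{Ri}, with an extra step in weight $2$.

\begin{lemma}\label{lem:ihara}
The $\OO[G]$-module $\bH$ is generated by $\bH^\flat$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:smooth}(iii) and admissibility, it suffices to show that $W^\flat\ne0$ for every nonzero subrepresentation $W\subseteq\bV$. Applying Lemma~\ref{lem:smooth}(ii) one prime at a time, we reduce to showing that no nonzero vector of $\bV$ is fixed by $\SL_2(\Q_\ell)$, for $\ell\in S$. Since $G$ permutes the components of the tower transitively, we may replace $\bV$ by $\varinjlim_nH^1(\Gamma(M^n),W_k)$, where $W_k=\Sym^{k-2}\F^2$. The space $W_k^\circ$ of $\SL_2(\Z_p)$-invariants is $\F$ for $k=2$ and $0$ otherwise.

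We use two vanishing results. First, $H^1(\SL_2(\Z_q),\F)=H^2(\SL_2(\Z_q),\F)=0$ for $q\ne p$, because a Sylow $p$-subgroup is cyclic and is inverted by an element of its normalizer. Second, $H^1(\SL_2(\Z_p),W_k)=0$. Indeed, $H^1(\SL_2(\F_p),W_k)$ embeds in the torus invariants of the cohomology of the unipotent subgroup, and that cohomology is the nontrivial character $t^{-k}$. The first congruence subgroup can contribute only for $k=4$. There the transgression is injective, since $\SL_2(\Z/p^2)\to\SL_2(\F_p)$ does not split.

Let $v$ be fixed by $\SL_2(\Q_\ell)$. It is also fixed by the principal congruence subgroup $\Gamma\subset\SL_2(\Z[1/\ell])$ of level some positive power of $M/\ell$. The group $\Gamma$ is the amalgam of the stabilizers $\Gamma_\pm$ of two adjacent vertices of the tree. Let $K_\pm$ be their closures in $\SL_2(\Q_\ell)$. By inflation-restriction and the first vanishing result, $v$ comes from unique classes $v_\pm\in H^1(\Gamma_\pm,W_k)$. Their difference on $\Gamma_+\cap\Gamma_-$ is inflated from a class
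\[
\delta(v)\in H^1(K_+\cap K_-,W_k^\circ),
\]
which is linear in $v$ and independent of $\Gamma$.

If $\delta(v)=0$, then $v$ comes from $H^1(\Gamma,W_k)$. Every subgroup of finite index in $\SL_2(\Z[1/\ell])$ is a congruence subgroup \cite{Se}, so this group is the $H^1$ of the congruence completion of $\Gamma$. It vanishes by the two results above. Thus $\delta$ is injective, which settles the case $k>2$.

Let $k=2$ and $g\in\prod_{q\in S,\,q\ne\ell}\SL_2(\Z_q)$. Choose $\gamma\in\SL_2(\Z)\cap K_+\cap K_-$ so close to $g$ that $\gamma v=gv$. Conjugation by $\gamma$ acts trivially on $H^1(K_+\cap K_-,\F)$, so $\delta(gv)=\delta(v)$ and $gv=v$. Hence $v$ is fixed by $\prod_{q\in S}\SL_2(\Z_q)$. By the first vanishing result it comes from $H^1(\SL_2(\Z),\F)=0$.
\end{proof}

\section{Deformation rings}\label{sec:def}

In this section we define the objects on the Galois side and bound their presentations degree by degree.

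\subsection{Gradings}
Let $t\in\F^\times$ act on
\[
P=\OO[[a_1,\dots,a_l,b_1,\dots,b_m,c_1,\dots,c_n]]
\]
by multiplying the $a_i$, $b_i$, $c_i$ by $1$, $[t]$, $[t]^{-1}$. An element has \emph{degree} $j$ if every $t$ multiplies it by $[t]^j$. The \emph{type} of a sequence of elements of degrees $0,1,-1$ is the triple that counts them, and the type of $P$ is $(l,m,n)$.

A \emph{graded ring} is a quotient of such a $P$ by a stable ideal. A \emph{graded module} is a module with compatible action that is generated by finitely many homogeneous elements. Such a module is the product of its homogeneous parts $N_j$, each $N_j$ is finite over $P_0$, and $N\mapsto N_j$ is exact. For an admissible representation we define $N_j$ by passing to the limit over small $K$. When we localize or form local cohomology, we replace $N$ by $\bigoplus_jN_j$.

\begin{definition}
A complex of graded free $P$-modules has \emph{size} $(l',m',n')$ if each element of a homogeneous basis has position $\alpha+\beta+\gamma$ and degree $\beta-\gamma$ for some
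\[
0\le\alpha\le l',\qquad0\le\beta\le m',\qquad0\le\gamma\le n'.
\]
We then say that it has \emph{excess} $(l-l',m-m',n-n')$.
\end{definition}

The Koszul complex on a sequence has size equal to the type of the sequence. Sizes add under tensor products.

\subsection{Local deformation rings}
For $\ell\in S$, let $\Lambda_\ell$ be the universal lifting ring of $\rb|_{\cG_\ell}$. It is a reduced complete intersection, flat of relative dimension $4$ over $\OO$ \cite[Theorem 2.5]{Sh}. We grade it by conjugation, so that upper right matrix entries have degree $1$.

\begin{theorem}[\cite{EH,Helm,HM}]\label{thm:LLF}
Up to isomorphism there is a unique admissible, $\Lambda_\ell$-torsion-free $\Lambda_\ell[\GL_2(\Q_\ell)]$-module $\cL_\ell$ such that $\cL_\ell^\flat$ is free of rank one and generates $\cL_\ell$, and such that the fibre at each minimal prime $\eta$ is $\pi(\rho_\eta)$. The fibre at an $\Eb$-point $y$ has finite length, and its constituents have the same supercuspidal support as those of $\pi(\rho_y)$.
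\end{theorem}

Fix a basis vector of $\cL_\ell^\flat$. By uniqueness, each $t\in\F^\times$ acts on $\cL_\ell$ by a unique semilinear equivariant automorphism fixing this vector. So $\cL_\ell$ is graded, and it is generated over $\Lambda_\ell$ in degree $0$.

Let $X_\ell\subset\mathbb P^1_{\Lambda_\ell}$ be the scheme of $\cG_\ell$-stable lines $L$ in the universal lift $\rho$, and put $\cB_\ell=H^0(X_\ell,\OO_{X_\ell})$. The character $\xi=\xi(L,\rho/L)$ of $D_\ell$ takes values in $(\cB_\ell)_0$.

The module $\cB_\ell$ is a version of the coherent Springer sheaf of \cite{BCHN,Hel,Zhu}. Its relation to $\cL_\ell$ in characteristic $0$ was studied by Hellmann \cite{Hel}. We resolve it by the geometric technique of Kempf and Weyman, which Snowden \cite{Sn} applied to deformation rings.

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item There is a graded power series ring $P_\ell$ surjecting onto $\Lambda_\ell$, over which $\Lambda_\ell$ has a Koszul resolution and $\cB_\ell$ has a free resolution, both of excess $(2,1,1)$.
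\item The values of $\xi$ generate $\cB_\ell$ over $\Lambda_\ell$, and $(\cL_\ell)_{U_\ell}\cong\cB_\ell$ as graded $\Lambda_\ell[D_\ell]$-modules.
\item The fibre of $\cL_\ell$ at every $\Eb$-point $y$ is $\pi(\rho_y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove (i), the first claim of (ii), and that $X_\ell$ is reduced of dimension $5$.

Suppose that $\bar\mu_1\ne\bar\mu_2$ on inertia. They then differ on its prime-to-$p$ part, so every lift is uniquely a sum of two characters. Thus $X_\ell$ consists of two copies of $\Spec\Lambda_\ell$, and $\Lambda_\ell$ is cut out by two relations of degree $0$ in a ring of type $(4,1,1)$. All the claims follow.

Otherwise we may twist so that $\rb|_{\cG_\ell}$ is unramified. A lift is then a pair of matrices with $\mathsf s\mathsf t=\mathsf t^\ell\mathsf s$. Their entries give $P_\ell$, of type $(4,2,2)$, and the equation has type $(2,1,1)$. On $\mathbb P^1_{P_\ell}$, let $\Theta$ be the tangent bundle and $\mathfrak b$ the bundle of endomorphisms preserving $L$. The locus $Z$ where $\mathsf s$ and $\mathsf t$ preserve $L$ is cut out by a regular section of $\Theta\oplus\Theta$. Inside $Z$, the scheme $X_\ell$ is cut out by the section $\mathsf s\mathsf t-\mathsf t^\ell\mathsf s$ of $\mathfrak b$.

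Locally on $Z$ we can write $\mathsf s=\sm{s_1}x0{s_2}$ and $\mathsf t=\sm{t_1}y0{t_2}$. The equations become
\[
t_1^{\ell-1}=t_2^{\ell-1}=1,\qquad\Bigl(s_1-s_2\sum_{i=0}^{\ell-1}t_1^it_2^{\ell-1-i}\Bigr)y+(t_2-t_1)x=0 .
\]
For any values of $t_1,t_2$ in a field, the last polynomial is nonzero and squarefree. So these equations define a reduced, $\OO$-flat complete intersection, and by excellence this persists after completion. Hence the section of $\mathfrak b$ is regular, and $X_\ell$ is reduced of dimension $5$.

The two Koszul complexes show that $\OO_{X_\ell}$ is an iterated extension, in the equivariant derived category, of the summands of $(\wedge^i\mathcal E)[i]$, where
\[
\mathcal E=\Theta^{-1}\oplus\Theta^{-1}\oplus\OO\oplus\OO\oplus\Theta .
\]
So the homology of $R\Gamma(X_\ell,\OO)\otimes^L_{P_\ell}\F$ in position $h$ is a subquotient of
\[
H^0(\mathbb P^1_\F,\wedge^h\mathcal E)\oplus H^1(\mathbb P^1_\F,\wedge^{h+1}\mathcal E).
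\]
This vanishes unless $0\le h\le4$. Nonzero degrees come only from $H^0(\Theta)$ and $H^1(\Theta^{-2})$. They equal $\pm1$, and they occur only for $1\le h\le3$. Therefore $R\Gamma(X_\ell,\OO)=\cB_\ell$, and its minimal resolution has size $(2,1,1)$. This proves (i).

Let $\mathcal I$ be the ideal sheaf of $X_\ell$. The cokernel of $\Theta^{-1}\oplus\Theta^{-1}\to\mathcal I$ is a quotient of $\mathfrak b^\vee$, so it has no $H^1$. Hence $H^1(\Theta^{-1})^2$ surjects onto $H^1(\mathcal I)=\operatorname{coker}(P_\ell\to\cB_\ell)$. In an affine coordinate $w$, the eigenvalue of $\sm abcd$ on $L$ is $a+bw$ on one chart and $c/w+d$ on the other. The difference is $w^{-1}$ times the equation expressing that $L$ is stable. So the eigenvalues of $\mathsf s$ and $\mathsf t$ on $L$ map to the two generators, and the values of $\xi$ generate $\cB_\ell$.

We now finish (ii). By (i), $\cB_\ell$ is maximal Cohen--Macaulay over $\Lambda_\ell$, and hence torsion-free. The geometric generic fibres of $X_\ell$ are finite and reduced. The tangent space of such a fibre at $L$ is $\Hom_{\cG_\ell}(L,\rho/L)$, so \eqref{eq:jac} applies at the minimal primes. The Jacquet module $N=(\cL_\ell)_{U_\ell}$ embeds in the product of its generic fibres. Thus $\Lambda_\ell[D_\ell]$ acts on $N$ through a faithful action of $\cB_\ell$. By the Iwasawa decomposition, $N$ is finitely generated.

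Let $\bar\xi$ be the reduction of $\xi$ modulo a maximal ideal $\mathfrak n$ of $\cB_\ell$. By Frobenius reciprocity, $N/\mathfrak nN$ is dual to $\Hom(\cL_\ell,\Ind\bar\xi)$. This space injects into the line $(\Ind\bar\xi)^\flat$, since $\cL_\ell^\flat$ generates. So $N$ is cyclic over the semilocal ring $\cB_\ell$. As $N\otimes_{\Lambda_\ell}\F$ lies in degree $0$, the degree-$0$ component of a generator is again a generator. This proves (ii).

For (iii), note that the fibre $\cL_y$ has exactly one generic constituent. By Theorem~\ref{thm:LLF} this suffices, unless $\rho_y^{\rm ss}=\mu\oplus\eps\mu$. In that case $X_\ell$ is finite near $y$ with reduced fibre, so (ii) shows that $\cL_y$ has the Jacquet module \eqref{eq:jac}. If $\rho_y$ is nonsplit, $\cL_y$ therefore has only the Steinberg constituent. If $\rho_y$ is split, $\cL_y$ has length two and admits a nonzero map to $I(\mu,\eps\mu)$. The image has a generic constituent, because $\cL_y^\flat$ generates, so the map is an isomorphism.
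\end{proof}

Put $\Lambda=\widehat\bigotimes_{\ell\in S}\Lambda_\ell$. Let $\cL$ be the tensor product over $\Lambda$ of the modules $\Lambda\otimes_{\Lambda_\ell}\cL_\ell$ for $\ell\in S$, and let $\cB_J$ be that of the $\Lambda\otimes_{\Lambda_\ell}\cB_\ell$ for $\ell\in J$. Then $r_J\cL\cong\cB_J$.

\subsection{The global deformation ring}\label{sec:global}
Let $\Lambda_p^{\rm FL}$ parametrize the Fontaine--Laffaille lifts of $\rb|_{\cG_p}$ of weight $k$. For $k=2$ these are the finite flat lifts. By \cite[\S2.4.1]{CHT}, this ring is formally smooth, and $\dim\Ext^1_{\rm FL}(\bar\mu_i,\bar\mu_j)$ is $0$ for $(i,j)=(1,2)$ and $1$ otherwise. So $\Lambda_p^{\rm FL}$ has type $(2,2,1)$. Moreover every such lift is an extension of an unramified character by $\eps^{k-1}$ times an unramified character.

Let $\rho=\sm abcd\colon\cG\to\GL_2(A)$ be the universal lift of $\rb$ that is Fontaine--Laffaille at $p$ and has $\rho(\iota)$ diagonal. The entries $a,b,c,d$ have degrees $0,1,-1,0$. Put
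\[
R=A_0,\qquad B=A_1,\qquad C=A_{-1},\qquad R_J=(A\otimes_\Lambda\cB_J)_0 .
\]
The $R$-modules $B$ and $C$ are generated by the values of $b$ and $c$. We give the basis vectors of $\cV=A^2$ the degrees $0$ and $1$. Then $\cG$ preserves the grading, and for a graded $A$-module $N$ we have
\[
(\cV\otimes_AN)_0=N_0\oplus N_{-1},
\]
the summands being cut out by $e_1$ and $e_2$. In particular $\Pi^\flat=R\oplus C$, and $\Pi^\flat$ generates $\Pi$ over $\OO[G]$.

Let $\bA$ be the derived version of $A$; see \cite{GV} and \cite[\S2]{Zhu}. It is the derived base change of the derived lifting ring of $\rb$ along the maps from the derived lifting rings at $p$ and $\infty$ to $\Lambda_p^{\rm FL}$ and $\OO$. The derived lifting ring at $\ell\in S$ is $\Lambda_\ell$, since the latter is a complete intersection of the expected dimension. So $\bA$ is a graded $\Lambda$-algebra with $H_0(\bA)=A$. We use nothing about $\bA$ beyond the next proposition.

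\begin{proposition}\label{prop:pres}
There are homogeneous variables $x$ and homogeneous elements $g_i$ of $Q=\Lambda[[x]]$, all of degree $0$ or $\pm1$, with $A=Q/(g)$ and with the following properties. Let $\bK$ be the Koszul algebra over $Q$ with generators $\theta_i$ and $\mathrm d\theta_i=g_i$.
\begin{enumerate}
\item If $\rb$ is not exceptional, then $\bA\simeq\bK$ and $\type(x)-\type(g)=(0,1,0)-|S|(2,1,1)$.
\item If $\rb$ is exceptional, then $\type(x)-\type(g)=-|S|(2,1,1)$. The algebra $\bA$ is obtained from $\bK$ by adjoining a divided power variable $u$, where $\mathrm du=z=\sum z_i\theta_i$ is a cycle of degree $1$. The $z_i$ generate in $A$ the ideal
\[
\mathfrak z=\bigl(b(\sigma),\ a(\sigma)-\eps(\sigma)d(\sigma):\sigma\in\cG\bigr).
\]
If one $\Lambda_\ell$ is replaced by its Koszul resolution, then any cycle lifting $z$ to the resulting Koszul algebra has a unit coefficient.
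\end{enumerate}
\end{proposition}

\begin{proof}
Let $N$ be an $A$-module of finite length. With coefficients in $N$, the tangent complex of each derived lifting ring has $H^0=Z^1(\ad\rho\otimes N)$ and $H^1=H^2(\ad\rho\otimes N)$, and no other cohomology. So the tangent complex $\mathfrak t_J(N)$ of $\bA$ over $\widehat\bigotimes_{\ell\in J}\Lambda_\ell$ has only $H^0$, $H^1$ and $H^2$, and
\[
H^2(\mathfrak t_J(N))=\operatorname{coker}\Bigl(H^2(\cG,\ad\rho\otimes N)\to\bigoplus_{v\in J\cup\{p\}}H^2(\cG_v,\ad\rho\otimes N)\Bigr).
\]
By Poitou--Tate duality this is $0$ for $J\ne S$, and it is $(\ad\rho(-1)\otimes N)_\cG$ for $J=S$. Since $2\le k\le p-2$, the space $(\ad\rb(-1))_\cG$ vanishes unless $\rb$ is exceptional. In that case it is a line, coming from the upper right entry.

Split $\ad\rb$ into its diagonal, upper and lower parts, whose dimensions are $\mathbf g=(2,1,1)$. By the Euler characteristic formulas, $\dim Z^1-\dim H^2$ is $\mathbf g+(0,1,1)$ for $\cG$, it is $(0,1,1)$ at $\infty$, it is $2\mathbf g$ at $p$, and it is $\mathbf g$ at $\ell\in S$. Adding the type of $\Lambda_p^{\rm FL}$, we find that $\mathfrak t_S(\F)$ has Euler characteristic $(0,1,0)-|S|\mathbf g$.

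Now build $\bA$ over $\Lambda$ minimally, by adjoining variables dual to $H^0(\mathfrak t_S(\F))$ and attaching $1$-cells and $2$-cells dual to $H^1$ and $H^2$. The choices can be made homogeneous, because passing to homogeneous parts is exact. On chain complexes, the $1$-cells give $\bK$, and a $2$-cell adjoins a divided power variable. This proves (i) and the first two claims of (ii).

In the exceptional case $H^2(\mathfrak t_S(N))=N/(z_i)N$, so $A/(z_i)\cong(\ad\rho(-1))_\cG$. Homomorphisms from this module to $N$ correspond to matrices $Y$ over $N$ with $\eps(\sigma)\rho(\sigma)Y=Y\rho(\sigma)$ for all $\sigma$. Taking $\sigma=\iota$ gives $Y=\sm0{y'}y0$. Then $(\eps a-d)y'=0$, which forces $y'=0$ because $\omega^2\ne1$. The remaining equations say that $\mathfrak zy=0$. So $(z_i)=\mathfrak z$. The last claim restates the vanishing of $H^2(\mathfrak t_{S\setminus\{\ell\}}(\F))$.
\end{proof}

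For a $\Lambda$-module $N$, the complex $f^!N$ is $R\Hom_Q(\bA,Q\otimes_\Lambda N)$, up to a shift of position and degree. We normalize the shift so that $f^!\Lambda\simeq\bA$. Since $\bK$ is self-dual, this gives the following complexes.

\begin{definition}\label{def:shriek}
If $\rb$ is not exceptional, then $f^!N=\bK\otimes_\Lambda N$. If $\rb$ is exceptional, put
\[
\cT(N)=\bigoplus_{i\in\Z}(\bK\otimes_\Lambda N)\phi^i,\qquad\text{with differential }\mathrm d+z\phi .
\]
Here $y\phi^i$ has position $h+1-2i$ and degree $j-i$ when $y$ has position $h$ and degree $j$. Then $f^!N$ is the subcomplex with $i\ge1$.
\end{definition}

Multiplication by $\theta_i$ is a homotopy from $g_i$ to $0$, so the homology of these complexes consists of $A$-modules. There is a natural map
\[
\partial\colon A\otimes_\Lambda N\to H_0(f^!N).
\]
It is the identity in the first case and $y\mapsto zy\phi$ in the second.

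\subsection{The map from $R$ to $\TT_\emptyset$}

\begin{proposition}\label{prop:generic}
\begin{enumerate}
\item The ring $R$ is finite over $\OO$ and generated by traces, and $R/BC\cong\OO[\Delta\times\Delta]$.
\item We have $R\otimes\Eb=\prod_{x\in\Sigma}\Eb$, and $C$ vanishes at the reducible points. In particular $R$ surjects onto $\TT_\emptyset$.
\item The fibre $\Pi_x$ is $\rho_x\otimes\pi_x$ if $\rho_x$ is irreducible, and $\eps^{k-1}\chi_1\otimes\pi_x$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The ring $R$ is topologically generated by the $a(\sigma)$, the $d(\sigma)$, and the $b(\sigma)c(\tau)=a(\sigma\tau)-a(\sigma)a(\tau)$. The elements $a(\sigma)$ and $d(\sigma)$ are combinations of the traces of $\sigma$ and $\iota\sigma$.

Let $\chi$ be an odd de Rham character with $\bar\chi|_{\cG_p}\ne1$. Consider the pseudodeformations of $1+\bar\chi$ with determinant $\chi$ whose restriction to $\cG_p$ is a sum of two characters. Pan \cite[Theorem 5.1.2]{Pan} proves that their universal ring is finite over the Iwasawa algebra that records the character lifting $1$ on inertia. We apply this after twisting by the Teichm\"uller lift of $\bar\chi_2^{-1}$. In our case the character lifting $1$ is unramified, and the determinant varies over the finite $\OO$-algebra $\OO[\Delta]$. So $R$ is finite.

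Modulo $BC$, the functions $a\eps^{1-k}$ and $d$ are characters unramified at $p$. This gives a surjection $\OO[\Delta\times\Delta]\to R/BC$. The universal diagonal lift gives its inverse.

(ii) Every $x\in\Sigma$ gives a point of $A$, and hence of $R$. To see this, diagonalize $\rho_x(\iota)$ and rescale the basis so that all off-diagonal entries have absolute value less than $1$. Conversely, let $R_x$ be a local factor of $R\otimes\Eb$, and let $\rho_x$ be the semisimple representation at its closed point. The $\cG$-module $\cV_0$ is a summand of $\cV$ and is finite over $\OO$, so $\cV_0[1/p]$ is crystalline.

Suppose that $\rho_x$ is irreducible. It is odd, ordinary of weight $k\ge2$, and residually reducible with distinct characters on $\cG_p$. So it is modular by \cite{SW}, and $x\in\Sigma$. Some $b(\sigma)c(\tau)$ is a unit in $R_x$, so $\cV_0\otimes_RR_x$ is a crystalline deformation of $\rho_x$ carrying the universal trace. By genericity of $\pi_x$, the Bloch--Kato condition at $\ell\in S$ is vacuous. So the tangent space of $R_x$ embeds in $H^1_f(\Q,\ad\rho_x)$. By \cite{NT}, this group vanishes provided the form does not have complex multiplication by a subfield of $\Q(\zeta_{p^\infty})$. That holds because the level is prime to $p$. Hence $R_x=\Eb$.

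Suppose that $\rho_x$ is reducible. Then $x\in\Sigma$ by (i). A functional $\lambda$ on the fibre of $C$ at $x$ defines a quotient of the fibre of $\cV_0$, which is a crystalline extension of $\eps^{k-1}\chi_1$ by $\chi_2$. Its class in $H^1(\cG,\eps^{1-k}\chi_2\chi_1^{-1})$ is locally trivial everywhere: the local $H^1_f$ at $p$ and the local $H^1$ at $\ell\in S$ vanish. The group of such classes is dual to a subgroup of $H^2(\cG,\eps^k\chi_1\chi_2^{-1})$, which is zero by \cite{So}. So the extension splits. The splitting respects the eigenspaces of $\iota$, so $\lambda$ kills every $c(\sigma)$ and $\lambda=0$. Thus $C\otimes_RR_x=0$, and $R_x=\Eb$ by (i).

(iii) If $\rho_x$ is irreducible, the fibre of $\bigoplus A_j$ at $x$ is a Laurent polynomial ring in a variable of degree $1$. So the fibre at $x$ of each homogeneous part of $A\otimes_\Lambda\cL$ is the fibre of $\cL$ at the point of $A$ constructed in (ii). If $\rho_x$ is reducible, the fibre of $\bigoplus A_j$ has no negative degrees. Since $\cL$ is generated in degree $0$, we get $e_2\Pi_x=0$, and $e_1\Pi_x$ is the fibre of $\cL$ at the diagonal representation $\rho_x$. In both cases we conclude by Proposition~\ref{prop:local}(iii).
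\end{proof}

\section{Bootstrapping from the Whittaker coinvariants}\label{sec:boot}

We first show that the modules $r_J\Pi$ have no torsion, apart from the exceptional case with $J=S$. We then match $\Pi^\flat$ with $\bH^\flat$ and deduce Theorem~\ref{thmB}.

\subsection{Commutative algebra lemmas}
Let $P$ have type $(l,m,n)$ with $m,n\ge2$, and put $s=l+m+n-1$. A bar denotes reduction modulo $p$. The first lemma is a standard computation for Segre products \cite{GW}.

\begin{lemma}\label{lem:depth}
The depth of the $\bar P_0$-module $\bar P_j$ is $s$ if $-m<j<n$, is $l+n$ if $j\ge n$, and is $l+m$ if $j\le-m$. The canonical module of $\bar P_0$ is $\bar P_{n-m}$.
\end{lemma}

\begin{proof}
We may assume $l=0$. Then $\bar P_j$ is the completion of $\bigoplus_iH^0(\mathbb P^{m-1}\times\mathbb P^{n-1},\OO(i+j,i))$. Its local cohomology groups $H^0$ and $H^1$ vanish, and $H^{q+1}=\bigoplus_iH^q(\OO(i+j,i))$ for $q\ge1$. By the K\"unneth formula there are only two contributions below $q=m+n-2$. They are $H^{m-1}\otimes H^0$, which occurs when $j\le-m$, and $H^0\otimes H^{n-1}$, which occurs when $j\ge n$. The last claim holds because the canonical bundle is $\OO(-m,-n)$.
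\end{proof}

Write $R\Gamma_b$ and $R\Gamma_c$ for local cohomology along $(b_1,\dots,b_m)$ and $(c_1,\dots,c_n)$.

\begin{lemma}\label{lem:acyclic}
Let $P\to A$ be a graded surjection, and let $F$ be a complex of graded free $P$-modules whose homology modules are $A$-modules.
\begin{enumerate}
\item If $F$ has excess $(0,1,0)$, then $\bar F_0$ and $\bar F_{-1}$ are exact in positive positions. If moreover $F$ is the Koszul complex on a sequence of type $(l,m-1,n)$, then the socle of $H_0(\bar F_{-1})$ has dimension at most one.
\item If $F$ has excess $(0,0,0)$ and $j\ge0$, then $\bar F_j$ is exact in positions greater than $\max(1,j)$.
\item If $F$ has excess $(0,0,0)$, then $R\Gamma_b(F)_j$ is acyclic for $j>0$, and for all $j$ it is exact in positions less than $j$. Also $R\Gamma_c(F)_0$ is exact in positive positions.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $R$ is finite over $\OO$, the homology of $\bar F_j$ has finite length. We use the acyclicity lemma \cite{PS}: a bounded complex with homology of finite length, whose term in position $h$ has depth at least $h-t$, is exact in positions greater than $t$.

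A basis element in position $h=\alpha+\beta+\gamma$ contributes $\bar P_{j'}$ to $\bar F_j$, where $j'=j-\beta+\gamma$. Lemma~\ref{lem:depth} leaves three cases.
\begin{itemize}[leftmargin=*]
\item If $-m<j'<n$, the depth is $s$. We have $h\le s$ in (i) and $h\le s+1$ in (ii).
\item If $j'\ge n$, then $0\le\beta\le j$. So $h\le l+n+j$, which exceeds the depth by at most $j$.
\item If $j'\le-m$, then $\beta-\gamma\ge m+j$. In both (i) and (ii) this forces $\gamma=0$. So $h\le l+\beta$ is at most the depth, and in (i) it is strictly less.
\end{itemize}
This proves (ii) and the first claim of (i).

In (i) with $j=-1$ the second case does not occur. So the term in position $h$ has depth greater than $h$ whenever $h<s$. Dimension shifting therefore embeds $\Hom(\F,H_0(\bar F_{-1}))$ in $\Ext^s(\F,-)$ of the term in position $s$. For the Koszul complex this term is the canonical module $\bar P_{n-m}$, and its $\Ext^s$ is a line.

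For (iii), note that $R\Gamma_b(F)$ is $F\otimes H^m_b(P)$ moved down by $m$ positions, and that $H^m_b(P)$ lies in degrees at most $-m$. A basis element contributes to degree $j$ only if $\beta-\gamma\ge m+j$. This requires $j\le0$ and $h-m\ge j$.

Similarly $H^n_c(P)$ lies in degrees at least $n$, and its part of degree $n$ is $\OO[[a_1,\dots,a_l]]$. Only basis elements with $\beta=0$ and $\gamma=n$ contribute to $R\Gamma_c(F)_0$. So this is a complex of finite free $\OO[[a_1,\dots,a_l]]$-modules in positions $0,\dots,l$, and its homology is finite over $\OO$. The acyclicity lemma applies to its reduction modulo $p$, and we conclude by Nakayama's lemma.
\end{proof}

\subsection{The reduction step}
From now on let $P=(\widehat\bigotimes_\ell P_\ell)[[x]]$. After adding redundant variables and relations, we may assume $m,n\ge2$. Tensor the resolutions of Proposition~\ref{prop:local}(i) with the Koszul complex on homogeneous lifts of the $g_i$. The modules $\Lambda_\ell$ and $\cB_\ell$ are $\OO$-flat, so we obtain a complex of graded free $P$-modules
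\begin{equation}\label{eq:FJ}
F^J\simeq\bK\otimes_\Lambda\cB_J .
\end{equation}
By Proposition~\ref{prop:pres}, its excess is $(0,0,0)$ if $\rb$ is exceptional and $(0,1,0)$ otherwise.

\begin{proposition}\label{prop:flat}
Assume that $\rb$ is not exceptional or that $J\ne S$, and let $j\in\{0,-1\}$. Then $(f^!\cB_J)_j$ has homology only in position $0$. This homology is torsion-free, and $\partial$ identifies it with $(A\otimes_\Lambda\cB_J)_j$. If $\rb$ is exceptional and $J\ne S$, then $\cT(\cB_J)$ is acyclic.

In all cases $R$ and $C$ are torsion-free, and the socle of $C/p$ has dimension at most one.
\end{proposition}

\begin{proof}
If $\rb$ is not exceptional, apply Lemma~\ref{lem:acyclic}(i) to $F^J$. Exactness modulo $p$ in positive positions gives exactness there over $\OO$, and shows that $H_0$ is torsion-free.

Suppose that $\rb$ is exceptional and $\ell\notin J$. Replace $\Lambda_\ell$ by its Koszul resolution, and $z$ by a homogeneous cycle $\tilde z$ lifting it. This changes the complexes of Definition~\ref{def:shriek} only by quasi-isomorphisms. By Proposition~\ref{prop:pres}(ii), we can take $\tilde z$ as one of the Koszul generators of degree $1$. So $\bK\otimes\cB_J$ is replaced by $K'\oplus\tilde zK'$, where $K'$ involves the other generators.

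The map $\tilde z\phi$ identifies $K'\phi^i$ with $\tilde zK'\phi^{i+1}$. Hence $\cT(\cB_J)$ is acyclic and $f^!\cB_J\simeq\tilde zK'\phi$. The complex $K'$ has one relation of degree $1$ fewer than before, so it has a free model of excess $(0,1,0)$. We conclude as in the first case.

For the last assertion take $J=\emptyset$, where the free model is a Koszul complex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Compare \eqref{eq:Hx} with Proposition~\ref{prop:generic}(iii). For each $x$ there is a surjection $\Pi_x\to\bH_x$ with kernel $\Pi_x^{G'}$. Any homomorphism $\Pi_x\to\bH_x$ is a multiple of it, because $\Pi_x$ is generated by the irreducible Galois module $\Pi_x^\flat$. Since $\Pi$ is finitely generated over $\OO[G]$, it follows that
\[
\Hom_{R[\cG\times G]}(\Pi[1/p],\bH[1/p])
\]
is free of rank one over $R[1/p]$. A generator $\Phi$ identifies $\bH^\flat$ with an $R[\cG]$-stable lattice in $R[1/p]\oplus C[1/p]$.

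By Lemma~\ref{lem:mult}, $e_1\bH^\flat$ is cyclic over $R$. We rescale $\Phi$ so that $e_1\bH^\flat=R$. Stability under $\cG$ then gives
\[
\bH^\flat=R\oplus C',\qquad C\subseteq C',\qquad BC'\subseteq R .
\]
We claim that $C'=C$. As $C'/C$ is torsion and $R/BC$ is torsion-free, we have $BC'=BC$. By Proposition~\ref{prop:flat} and Lemma~\ref{lem:mult}, the $\OO$-duals of $C$ and $C'$ are cyclic $R$-modules. The second is contained in the first, so $C=rC'$ for some $r\in R$. Thus $BC=rBC$. If $r$ is a unit, the claim holds. Otherwise $BC=0$ by Nakayama's lemma. Then every $\rho_x$ is reducible, so $C[1/p]=0$ and $C=C'=0$.

So $\Phi$ carries $\Pi^\flat$ onto $\bH^\flat$. These generate $\Pi$ and $\bH$ by Lemma~\ref{lem:ihara}, so $\Phi$ induces a surjection $\Pi\to\bH$. Let $\Pi'$ be its kernel. If $\rb$ is not exceptional or $J\ne S$, then $r_J\Pi'$ is torsion. It lies in $r_J\Pi=(\cV\otimes_\Lambda\cB_J)_0$, so it vanishes by Proposition~\ref{prop:flat}. By Lemma~\ref{lem:smooth}(ii), $\Pi'\subseteq\Pi^{G'}$, and $\Pi'=0$ unless $\rb$ is exceptional. Finally $\Pi'=\Pi^{G'}$, because $\bH^{G'}=0$.
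\end{proof}

\section{The fundamental class}\label{sec:fund}

It remains to understand $f^!\cL$ and $\Pi^{G'}$ when $\rb$ is exceptional. Both sides of our theorems are compatible with twisting by the Teichm\"uller lift of $\bar\chi_1$. So in \S\S\ref{sec:periodic}--\ref{sec:kernel} we assume that $\rb=\omega\oplus1$.

\subsection{The periodic complex}\label{sec:periodic}
Put $\cM=f^!\cL$ and $\cT=\cT(\cL)$. The quotient $\cT/\cM$ lies in positions at least $1$. Its $H_1$ is $A\otimes_\Lambda\cL$, and its $H_2$ is a quotient of $H_1(\bK\otimes_\Lambda\cL)$. So there is an exact sequence
\begin{equation}\label{eq:les}
H_1(\cM)\to H_1(\cT)\to A\otimes_\Lambda\cL\xrightarrow{\ \partial\ }H_0(\cM)\to H_0(\cT)\to0,
\end{equation}
and $H_h(\cM)=H_h(\cT)$ for $h<0$. Multiplication by $\phi$ gives isomorphisms of $R[G]$-modules
\begin{equation}\label{eq:period}
H_h(\cT)_0\cong H_{h-2}(\cT)_{-1}.
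\end{equation}

\begin{lemma}\label{lem:T}
\begin{enumerate}
\item The homology of $\cT$ is fixed by $G'$ and killed by $\mathfrak z$.
\item For $j\in\{0,-1\}$, we have $H_h(\cM)_j=0$ if $h>0$, and $H_0(\cM)_j$ is torsion-free.
\item We have $H_h(\cT)_0=0$ for $h\le0$, and $H_2(\cT)_0$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Proposition~\ref{prop:flat} and Lemma~\ref{lem:smooth}(ii) give the first claim. They also show that $\cT$ and $\cT(\cB_S)$ have the same homology. Contraction against $\theta_i$ is a homotopy from $z_i\phi$ to $0$, and $\phi$ is invertible on $\cT$. This gives the second claim.

(ii) It suffices to check this after applying each $r_J$, and by Proposition~\ref{prop:flat} only $J=S$ remains. Let $F=F^S$ be as in \eqref{eq:FJ}. Filter $(f^!\cB_S)_j$ by the powers of $\phi$. The filtration is finite in each position. Modulo $p$, the $i$-th piece is $\bar F_{j+i}$ moved down by $2i-1$ positions. Since $\max(1,j+i)\le2i-1$ for $i\ge1$, Lemma~\ref{lem:acyclic}(ii) shows that each piece is exact in positive positions. The claim follows.

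(iii) By (i), the variables $b_i$ kill the homology of $\cT(\cB_S)$, so $\cT(\cB_S)\simeq R\Gamma_b\cT(\cB_S)$. In degree $0$, the $i$-th piece of the latter is $R\Gamma_b(F)_i$ moved up by $1-2i$ positions. By Lemma~\ref{lem:acyclic}(iii), it is acyclic for $i>0$. For $i\le0$ its homology lies in positions at least $1-i\ge1$. This proves the first claim.

By (ii), $H_2(\cT)_0$ is a subquotient of $H_1(F)_0$. By (i), it vanishes at the irreducible points of $R[1/p]$. At a reducible point, the variables $c_i$ kill the homology of $F$, by Proposition~\ref{prop:generic}(ii). So $F$ and $R\Gamma_c(F)$ agree after localizing there, and $H_1(F)_0$ vanishes there by Lemma~\ref{lem:acyclic}(iii).
\end{proof}

\begin{proposition}\label{prop:middle}
The map $\partial\colon\Pi\to(\cV\otimes_AH_0(\cM))_0$ is surjective with kernel $\Pi^{G'}$.
\end{proposition}

\begin{proof}
By \eqref{eq:les} and Lemma~\ref{lem:T}(i), the kernel and cokernel are fixed by $G'$. The target is torsion-free. To prove that $\partial$ kills $\Pi^{G'}$, we may therefore work at a point $\rho_x=\eps\chi\oplus\chi$, and we may apply $r_S$.

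The fibre of $R_S$ at $x$ is a product of copies of $\Eb$, indexed by the choices of a stable line at each $\ell\in S$. The torus acts on $\Pi_x^{G'}$ by $\xi(\chi,\eps\chi)$. So $r_S\Pi_x^{G'}$ is the factor $x'$ where every chosen line has character $\chi$.

Consider an $\Eb$-point of $\bigoplus_j(A\otimes_\Lambda\cB_S)_j$ above $x'$. After rescaling by means of the grading, it extends continuously to $A\otimes_\Lambda\cB_S$. It then defines a crystalline extension of $\chi$ by $\eps\chi$ that splits at every $\ell\in S$. Its Kummer class in $\Z[1/M]^\times\otimes\Eb$ has valuation $0$ at every $\ell\in S$, so the class is zero. Hence $B$ vanishes at the point.

It follows that the $b_i$ act nilpotently on the homology of $f^!\cB_S$ localized at $x'$. So this localization agrees with that of $R\Gamma_b(f^!\cB_S)$. The latter is acyclic in degree $0$ by Lemma~\ref{lem:acyclic}(iii), since only pieces with $i\ge1$ occur. Thus $\ker\partial=\Pi^{G'}$.

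By Theorem~\ref{thmB}, $\partial$ now embeds $\bH$ in the target. By \eqref{eq:les} and \eqref{eq:period}, the cokernel is $H_0(\cT)_0\oplus H_2(\cT)_0$, which is torsion by Lemma~\ref{lem:T}(iii). As the target is torsion-free, the $p$-torsion of the cokernel embeds in $(\bH/p)^{G'}$. But a class fixed by $\prod_{\ell\in S}\SL_2(\Z_\ell)$ descends on each component to $H^1_c(Y(1),\F)=0$. So the cokernel is zero.
\end{proof}

\subsection{The $\OO[\Delta]$-module structure of the kernel}\label{sec:kernel}
Put $\cN=e_1\Pi^{G'}$. By \eqref{eq:les}, Lemma~\ref{lem:T}(ii) and Proposition~\ref{prop:middle},
\begin{equation}\label{eq:N}
\cN\cong H_1(\cT)_0 .
\end{equation}
So $\cN$ is a module over $(A/\mathfrak z)_0$. By Proposition~\ref{prop:generic}(i) this ring is $\OO[\Delta]$, with $a=\eps\nu$ and $d=\nu$.

\begin{proposition}\label{prop:N}
The module $\cN$ is free of rank one over $\OO[\Delta]$, and $G$ acts on it by $\nu\circ\det$.
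\end{proposition}

\begin{proof}
Both claims hold after inverting $p$, by Proposition~\ref{prop:generic}(iii). So it suffices to prove that $\dim\cN/\m\cN\le1$.

Let $K=\prod_{\ell\in S}\GL_2(\Z_\ell)$, and let $K_1\subset K$ be a small normal open subgroup. Consider the Hochschild--Serre spectral sequence
\[
H_i\bigl(K/K_1,H_j(Y_{K_1},\OO)\bigr)\Longrightarrow H_{i+j}(\SL_2(\Z),\OO).
\]
Localize at $\m$ and apply $e_1=(1-\iota)/2$. This kills the abutment, and by \eqref{eq:H2} it kills the row $j=0$. By Poincar\'e duality, the remaining row is $H_*(K,e_1\bH)$, which must therefore vanish. Hence $\cN_K\cong(e_1\Pi)_K$. If $W$ is the smooth dual of $e_1\Pi/\m e_1\Pi$, we obtain a Hecke-equivariant isomorphism
\[
W^K\cong\Hom_K(\cN/\m\cN,\F).
\]

Both $G'$ and the centre of $G$ act trivially on $\cN/\m\cN$. So this space is a sum of characters $\eta\circ\det$ with $\eta^2=1$. Since $\cN$ embeds in $R_S$, the restriction of such a character to $D_\ell$ is $\xi(1,\omega)$ or $\xi(\omega,1)$. Thus $\eta_\ell$ is unramified, and it is trivial unless $\ell\equiv-1\bmod p$. Therefore $K$ acts trivially on $\cN/\m\cN$, and the spherical operator $T_\ell$ acts by $(\ell+1)\eta_\ell(\ell)$. In every case this equals the scalar $\ell+1\in\F$.

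The representation $e_1\Pi/\m e_1\Pi$ is generated by the line $(e_1\Pi/\m e_1\Pi)^\flat=R/\m$. By Lemma~\ref{lem:smooth}(iii), $W^\flat$ is a line, and every nonzero subrepresentation of $W$ contains it. So $W$ embeds in the space of Whittaker functions. A spherical Whittaker function with trivial central character and given eigenvalues of the $T_\ell$ is determined by its value at $1$, by the usual recursion. Hence $\dim W^K\le1$, as required.
\end{proof}

\subsection{Proving the modularity theorems}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Suppose that $\rb$ is not exceptional. By Proposition~\ref{prop:flat} and Lemma~\ref{lem:smooth}(ii), the right side vanishes for $i\ne0$, and so does the left side. For $i=0$ the statement is Theorem~\ref{thmB}.

Now let $\rb=\omega\oplus1$. For $i<0$ both sides vanish, by Lemma~\ref{lem:T}(ii). For $i=0$, combine Proposition~\ref{prop:middle} with Theorem~\ref{thmB}. For $i>0$, the right side is
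\[
H_{-i}(\cT)_0\oplus H_{-i}(\cT)_{-1}\cong H_{-i}(\cT)_0\oplus H_{2-i}(\cT)_0
\]
by \eqref{eq:period}. By Lemma~\ref{lem:T}(iii) and \eqref{eq:N}, this is zero for $i\ge2$, and it is $0\oplus\cN$ for $i=1$. In the latter case $\cG$ acts through the entry $d=\nu$. Proposition~\ref{prop:N} and \eqref{eq:H2} identify this module with $\bH^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Proposition~\ref{prop:local}(ii), $R_J$ is generated over $R$ by the values of $\xi$ at the primes in $J$. By Theorem~\ref{thmB}, its action on $r_J\Pi=R_J\oplus CR_J$ therefore induces a surjection $R_J\to\TT_J$. The vector $(1,0)$ generates $r_J\Pi$ over $R_J[\cG]$. So the kernel is the annihilator of the image of this vector in $r_J\bH$, namely $r_J(e_1\Pi^{G'})$. This vanishes unless $\rb$ is exceptional and $J=S$. In that case Proposition~\ref{prop:N} applies.
\end{proof}

\begin{remark}\label{rem:LMP}
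For $k=2$, the ring $R$ is the finite flat pseudodeformation ring $R'$ of \cite{WWE19}, with scalars extended to $\OO$. Indeed, $R'\to R$ is surjective by Proposition~\ref{prop:generic}(i). The universal finite flat Cayley--Hamilton algebra is a generalized matrix algebra over $R'$. By \cite[\S1.3]{BC}, it embeds in the matrix algebra over a graded ring whose part of degree $0$ is $R'$. The completion of that ring receives a graded map from $A$, which gives an inverse $R\to R'$.

Take $\rb=\omega\oplus1$ and $S=\{N\}$. Then the case $J=\emptyset$ of Theorem~\ref{thmC} is the isomorphism $R_{\Gamma_1(N^2)}\cong\TT_{\Gamma_1(N^2)}$ of \cite{LMP}. Twisting by the square root of $\eps^{-1}\det\rho$ writes each side as the tensor product of $\OO[\Delta]$ with the ring of level $\Gamma_0(N^2)$. So the isomorphism at that level follows as well.
\end{remark}

\begin{thebibliography}{WWE21}

\bibitem[BC09]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

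\bibitem[BCHN24]{BCHN} D. Ben-Zvi, H. Chen, D. Helm, and D. Nadler, \emph{Coherent Springer theory and the categorical Deligne--Langlands correspondence}, Invent. Math. \textbf{235} (2024).

\bibitem[BZ76]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976).

\bibitem[B\"oc03]{Bo} G. B\"ockle, appendix to C. Khare, \emph{On isomorphisms between deformation rings and Hecke rings}, Invent. Math. \textbf{154} (2003).

\bibitem[CE05]{CE} F. Calegari and M. Emerton, \emph{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. \textbf{160} (2005).

\bibitem[Car86]{Car} H. Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986).

\bibitem[CHT08]{CHT} L. Clozel, M. Harris, and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).

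\bibitem[Eme11]{Em} M. Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.

\bibitem[EGH22]{EGH} M. Emerton, T. Gee, and E. Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[EH14]{EH} M. Emerton and D. Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[FJ95]{FJ} G. Faltings and B. Jordan, \emph{Crystalline cohomology and $\GL(2,\Q)$}, Israel J. Math. \textbf{90} (1995).

\bibitem[GV18]{GV} S. Galatius and A. Venkatesh, \emph{Derived Galois deformation rings}, Adv. Math. \textbf{327} (2018).

\bibitem[GW78]{GW} S. Goto and K. Watanabe, \emph{On graded rings, I}, J. Math. Soc. Japan \textbf{30} (1978).

\bibitem[Hel23]{Hel} E. Hellmann, \emph{On the derived category of the Iwahori--Hecke algebra}, Compos. Math. \textbf{159} (2023).

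\bibitem[Hel16]{Helm} D. Helm, \emph{Whittaker models and the integral Bernstein center for $\GL_n$}, Duke Math. J. \textbf{165} (2016).

\bibitem[HM18]{HM} D. Helm and G. Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. \textbf{214} (2018).

\bibitem[HPW26]{HPW} C. Hsu, A. Pozzi, and C. Wang-Erickson, \emph{Universal modularity conjectures for elliptic modular forms: obstructions}, arXiv:2612.04287.

\bibitem[JNW24]{JNW} C. Johansson, J. Newton, and C. Wang-Erickson, \emph{Moduli stacks of Galois representations and the $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$}, arXiv:2403.19565.

\bibitem[Kat77]{Ka} N. Katz, \emph{A result on modular forms in characteristic $p$}, Lecture Notes in Math. \textbf{601}, Springer, 1977.

\bibitem[LMP26]{LMP} J. Lang, K. M\"uller, and B. Palvannan, \emph{Modularity theorems for Eisenstein congruences in prime-power level}, arXiv:2608.20125.

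\bibitem[LPW26]{LPW} J. Lang, R. Pollack, and P. Wake, \emph{Counting level-raising congruences using modular representation theory}, arXiv:2609.05144.

\bibitem[LW25]{LW} J. Lang and P. Wake, \emph{The Eisenstein ideal at prime-square level has constant rank}, Proc. Natl. Acad. Sci. USA \textbf{122} (2025).

\bibitem[NT23]{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Pan22]{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[PS73]{PS} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973).

\bibitem[Rib84]{Ri} K. Ribet, \emph{Congruence relations between modular forms}, Proc. ICM (Warsaw, 1983), PWN, 1984.

\bibitem[Ser70]{Se} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. \textbf{92} (1970).

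\bibitem[Sho18]{Sh} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\ne p$}, Duke Math. J. \textbf{167} (2018).

\bibitem[SW99]{SW} C. Skinner and A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES \textbf{89} (1999).

\bibitem[Sno18]{Sn} A. Snowden, \emph{Singularities of ordinary deformation rings}, Math. Z. \textbf{288} (2018).

\bibitem[Sou79]{So} C. Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. \textbf{55} (1979).

\bibitem[WWE19]{WWE19} P. Wake and C. Wang-Erickson, \emph{Deformation conditions for pseudorepresentations}, Forum Math. Sigma \textbf{7} (2019).

\bibitem[WWE20]{WWE20} P. Wake and C. Wang-Erickson, \emph{The rank of Mazur's Eisenstein ideal}, Duke Math. J. \textbf{169} (2020).

\bibitem[WWE21]{WWE21} P. Wake and C. Wang-Erickson, \emph{The Eisenstein ideal with squarefree level}, Adv. Math. \textbf{380} (2021).

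\bibitem[Zhu20]{Zhu} X. Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}

\end{document}
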